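\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Frequency of harmonic functions]{Growth of the frequency of harmonic functions on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove, in every dimension $n\ge3$, the conjecture of Colding and Minicozzi that a harmonic function of polynomial growth has bounded frequency when the Ricci curvature is nonnegative and the volume growth is Euclidean. For $n\ge4$ the frequency can exceed any given function of size $o(\log r)$ along a sequence of radii. Under quadratic curvature decay, which our four-dimensional examples have, it is always $o(\log r)$.
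\end{abstract}

\section{Introduction}

We study how unevenly a harmonic function can grow from one scale to the next. Let $(\mathcal M,g)$ be a complete manifold of dimension $n\ge3$ with $\Ric\ge0$. Suppose that it has Euclidean volume growth, that is, $\operatorname{Vol}B_r\ge cr^n$ for the balls $B_r$ about a point $o$. Let $u$ be a nonconstant harmonic function and put
\[
M(r)=\sup_{B_r}|u|.
\]
We say that $u$ has polynomial growth of order at most $d$ if $M(r)\le C(1+r)^d$. Let $G$ be the minimal positive Green function with pole $o$, and let $b$ be the multiple of $G^{1/(2-n)}$ which is asymptotic to the distance from $o$. Following Colding and Minicozzi \cite{CM1}, set
\[
I(r)=r^{1-n}\int_{b=r}u^2|\nabla b|,\qquad
D(r)=r^{2-n}\int_{b\le r}|\nabla u|^2,\qquad
U(r)=\frac{D(r)}{I(r)}.
\]
The function $U$ is the \emph{frequency} of $u$. It is the local exponent of growth, in the sense that
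\begin{equation}\label{local}
\frac12\log\frac{I(r_2)}{I(r_1)}=\int_{r_1}^{r_2}\frac{U(s)}{s}\,ds .
\end{equation}
In $\RR^n$ the frequency is nondecreasing, so it never exceeds the order of growth. Colding and Minicozzi \cite{CM2} conjectured that on every manifold as above, a harmonic function of polynomial growth has bounded frequency. We take the formulation from \cite[Section 1]{Xu}.

Our purpose is to show that the conjecture is false and to find out by how much it fails. In every dimension $n\ge3$ there are counterexamples on $\RR^n$ whose metrics are as close as we please to the Euclidean one in the bi-Lipschitz sense (Theorems \ref{four} and \ref{three}). For $n\ge4$ and any positive function $\Psi(r)=o(\log r)$ we can arrange that $\limsup U/\Psi=\infty$. On the other hand, $U(r)=o(\log r)$ whenever the curvature decays quadratically (Theorem \ref{upper}). Our four-dimensional examples have this decay, so for that class the answer is exact. We do not determine the optimal rate in dimension three, nor whether the bound $o(\log r)$ holds without curvature decay.

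Let us recall what was known. In \cite{CM1} the frequency of a function of polynomial growth is controlled along suitable sequences of radii, and on those scales the function is shown to almost separate variables. Xu \cite{Xu} proved the conjecture when the tangent cone at infinity is unique. His three circles theorems require an exponent which is not a degree of homogeneity on any tangent cone. Tangent cones need not be unique, by Perelman \cite{Per}, and Colding and Naber \cite{CN} showed how to realize slowly varying families of cross-sections with a common volume form. Recently such moving cross-sections were used in \cite{OA1,OA2} to disprove Yau's Euclidean bound for the number of harmonic functions of given integer growth. The closest of these to our work is \cite{OA1}, which uses Berger spheres and lets one function run through several exponents in turn. There each constructed function keeps a fixed spherical degree. Here the degree has to rise arbitrarily high and then come down again.

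Our upper bound draws on a paper of Ramachandran \cite{Ram}. He showed that for a positive harmonic function vanishing on the boundary of a cone-like domain, the logarithm of the maximum is asymptotic to $\int^r\alpha(s)\,ds/s$. Here $\alpha(s)$ is the characteristic constant of the cone that approximates the domain at scale $s$. His idea is to rescale, identify the limit on a cone, and then add up the local exponents. In Section 2 we apply this scheme to the Green function. It shows that $U$ can only decrease slowly, and summing by \eqref{local} gives the upper bound.

For the examples we prescribe the local exponents and build the manifold. In \cite{Ram} positivity selects the first eigenvalue of each cross-section, but for a function of variable sign every eigenvalue is available. On a fixed cone a faster mode can take over from a slower one, and never conversely. We therefore deform the cross-section until a mode of \emph{lower} degree has become the faster one, let it take over, and deform back. Repeating this lowers the degree as far as we wish. At each takeover we cut a mode off where it is exponentially small, and absorb the error in the metric. This way of gluing modes comes from the counterexamples to unique continuation of Pli\'s \cite{Plis}, Miller \cite{Mil} and Filonov \cite{Fil}; see also \cite{KLP}. What has to be added is that the gluing is compatible with $\Ric\ge0$, and that in dimension four it takes a time independent of the degree.

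\section{Manifolds with Quadratic Curvature Decay}

\subsection{Notation and definitions}

We keep the notation of the introduction and write $\rho$ for the distance to $o$. The following facts hold on every complete manifold with $n\ge3$, $\Ric\ge0$ and Euclidean volume growth. They are proved in \cite{CC,CM1,CM2} and collected in \cite[Section 2]{Xu}. First, $b/\rho\to1$ at infinity, and
\begin{equation}\label{green}
r^{-n}\int_{b\le r}\Big(\big||\nabla b|^2-1\big|^2+|\Hess b^2-2g|^2\Big)\to0\qquad\text{as }r\to\infty .
\end{equation}
Second, $r^{1-n}\int_{b=r}|\nabla b|$ is a positive constant, and $I'=2D/r$. The last identity is \eqref{local}.

We shall need to compare $I$ with $M$. For large $r$,
\begin{equation}\label{compare}
c\,M(r/6)^2\le I(r)\le C\,M(2r)^2 .
\end{equation}
The upper bound holds because $\{b\le r\}\subset B_{2r}$. For the lower bound, note that $|\nabla u|^2$ is subharmonic by Bochner's formula. The mean value inequality \cite{LS} bounds its supremum on $B_s$ by a constant times its average on $B_{2s}\subset\{b\le3s\}$. Hence $M(s)\le|u(o)|+C\,D(3s)^{1/2}$. Now $M(s)\to\infty$ by Yau's Liouville theorem \cite{Yau}, so $M(s)^2\le CD(3s)$ for large $s$. Finally $r^{n-2}D(r)$ is nondecreasing, so that $I(6s)\ge\int_{3s}^{6s}2D(r)\,dr/r\ge cD(3s)$.

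\begin{definition}
The manifold has quadratic curvature decay if $|\Rm|\le C(1+\rho)^{-2}$.
\end{definition}

\subsection{Theorem for quadratic curvature decay}

\begin{theorem}\label{upper}
Let $\mathcal M$ be complete of dimension $n\ge3$, with $\Ric\ge0$, Euclidean volume growth and quadratic curvature decay. Then every nonconstant harmonic function of polynomial growth satisfies $U(r)=o(\log r)$ as $r\to\infty$.
\end{theorem}

\begin{proof}
We begin by rescaling.

\begin{lemma}\label{rescale}
We have $|\nabla b|\to1$ and $|\Hess b^2-2g|\to0$ uniformly at infinity.
\end{lemma}

\begin{proof}
Let $r_k=\rho(x_k)\to\infty$, and put $g_k=r_k^{-2}g$ and $b_k=b/r_k$. On the $g_k$-ball of radius $1/2$ about $x_k$ the curvature is bounded independently of $k$. By volume comparison, every ball of radius $s$ has volume at least $cs^n$. These two bounds give a lower bound for the injectivity radius near $x_k$ \cite{CGT}. They therefore give harmonic coordinates on a ball of fixed radius, in which $g_k$ is uniformly elliptic and bounded in $C^{1,1/2}$ \cite{JK}.

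On that ball $b_k^{2-n}$ is harmonic and lies between two positive constants. By the Schauder estimates, $b_k$ is bounded in $C^{2,1/2}$ on a smaller ball. Thus $|\nabla b_k|^2-1$ and $|\Hess b_k^2-2g_k|$, computed in $g_k$, are equicontinuous near $x_k$. Their $L^2$ norms tend to zero by \eqref{green}, so their values at $x_k$ tend to zero. Both quantities are scale invariant.
\end{proof}

The next computation follows Garofalo and Lin \cite{GL}. Let $V$ be a smooth vector field equal to $b\nabla b/|\nabla b|^2$ outside a compact set. By Lemma \ref{rescale},
\[
b\,\nabla|\nabla b|^2=\Hess b^2(\nabla b)-2|\nabla b|^2\nabla b\to0,
\]
and therefore $\nabla V$ tends to the identity at infinity. Put $\mathcal E(r)=r^{n-2}D(r)$. The proof of \eqref{compare} shows that $\mathcal E(r)\to\infty$. We integrate the identity
\[
\dv\big(|\nabla u|^2V-2\langle V,\nabla u\rangle\nabla u\big)=|\nabla u|^2\dv V-2\langle\nabla_{\nabla u}V,\nabla u\rangle
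\]
over $\{b\le r\}$, with $r$ large. Writing $u_\nu$ for the normal derivative and using the coarea formula, we get
\[
r\mathcal E'(r)=2r\int_{b=r}\frac{u_\nu^2}{|\nabla b|}+(n-2+o(1))\,\mathcal E(r).
\]
Since $\mathcal E=\int_{b=r}uu_\nu$, the Cauchy--Schwarz inequality shows that the first term on the right is at least $2U\mathcal E$. So $rD'/D\ge2U-o(1)$. As $rI'/I=2U$, it follows that $rU'/U\ge-o(1)$.

It remains to add up the local exponents. Fix $\eps>0$. For large $r$ and all $s\ge r$ we have $U(s)\ge U(r)(r/s)^\eps$. If $u$ has order at most $d$, then \eqref{local} and \eqref{compare} give
\[
U(r)\,\frac{1-r^{-\eps}}{\eps}\le\int_r^{r^2}\frac{U(s)}s\,ds\le2d\log r+C .
\]
Hence $\limsup U(r)/\log r\le2d\eps$, and $\eps$ was arbitrary.
\end{proof}

\section{Cone-like Metrics in Dimension Four}

\subsection{Notation and definitions}

The definitions below serve for the next section too, so we let $m$ be $2$ or $3$. Fix a small number $0<\gamma<1/100$. A \emph{link family} is a smooth family $h_\tau$, $|\tau|\le\gamma$, of metrics on $\Sp^m$ with a common volume form, such that $h_0$ is the unit round metric and
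\begin{equation}\label{link}
-2h_\tau\le\partial_\tau h_\tau\le2h_\tau,\qquad \Ric_{h_\tau}\ge(m-1)(1-4\gamma)h_\tau .
\end{equation}
Constants may depend on $\gamma$ and on the family.

Fix a smooth function $\chi:\RR\to[0,1]$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Put $\beta(s)=\chi(s)\chi(5-s)$. Suppose that we are given $\tau_0=0$, and for $k\ge1$ numbers $\tau_k\in[-\gamma,\gamma]$ and $L_k$ with
\begin{equation}\label{lengths}
L_k\ge L_*,\qquad\sum_kL_k^{-1/2}\le\gamma/5 .
\end{equation}
Here $L_*$ is a large constant, fixed in Lemmas \ref{curv} and \ref{degrees}. Let $t_0=1$ and $t_k=t_{k-1}+5L_k$. We call $[t_{k-1},t_k]$ the $k$-th \emph{step}, and divide it into five \emph{parts} of length $L_k$. The third and fourth parts meet at $c_k=t_{k-1}+3L_k$.

Define smooth functions $a(t)$ and $\tau(t)$ as follows, a dot denoting $d/dt$. For $t\le1$ let $\tau=0$, and let $a$ be nonincreasing, equal to $1$ for $t\le0$ and to $1-5\gamma$ near $t=1$. On the $k$-th step let
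\[
\dot a=-L_k^{-3/2}\beta\Big(\frac{t-t_{k-1}}{L_k}\Big),\qquad
\tau=\tau_{k-1}+(\tau_k-\tau_{k-1})\chi\Big(\frac{t-t_{k-1}}{L_k}-1\Big).
\]
Thus $a\ge1-6\gamma$, and $\tau$ moves only during the second part of each step. Put
\[
f(t)=\exp\int_0^ta,\qquad R(t)=\int_{-\infty}^tf,\qquad
\hat g=dt^2+h_{\tau(t)},\qquad\bar g=f^2\hat g=dR^2+f^2h_{\tau(t)} .
\]
We regard $\bar g$ as a metric on $\RR^{m+1}$ with $|x|=R(t)$. It is Euclidean on the unit ball. Since $f=\int_{-\infty}^taf$, we have
\begin{equation}\label{radius}
1-6\gamma\le f/R=\frac{d}{dt}\log R\le1 .
\end{equation}
Gradients and $C^j$ norms will refer to $\hat g$. We write $\nabla_h$, $\dv_h$ and $\Delta_h$ for the operators of $h=h_{\tau(t)}$. Because the volume form of $h$ is fixed,
\[
\cL u:=f^2\Delta_{\bar g}u=\ddot u+(m-1)a\dot u+\Delta_hu .
\]

\begin{definition}\label{conelike}
Let $S$ be a smooth field of $\hat g$-symmetric endomorphisms, supported in the middle three parts of the steps, with $\|S\|_{C^2}\le L_k^{-7/4}$ on the $k$-th step. We call
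\[
g=\det(\mathrm{Id}+S)^{1/(m-1)}\,\bar g\big((\mathrm{Id}+S)^{-1}\cdot,\cdot\big)
\]
a cone-like metric.
\end{definition}

The determinant is chosen so that $\sqrt{\det g}\,g^{-1}=\sqrt{\det\bar g}\,(\mathrm{Id}+S)\bar g^{-1}$. Consequently, if $S\nabla u$ is tangent to the spheres $\{t=\text{const}\}$, then $u$ is harmonic for $g$ exactly when
\begin{equation}\label{harm}
\cL u+\dv_h(S\nabla u)=0 .
\end{equation}
Where $\nabla u\ne0$ this equation for $S$ is easy to solve. If $F$ is tangent to the spheres and $\dv_hF=-\cL u$, we may take
\begin{equation}\label{S}
S=\frac{F\otimes\nabla u+\nabla u\otimes F}{|\nabla u|^2}-\frac{\langle F,\nabla u\rangle}{|\nabla u|^4}\,\nabla u\otimes\nabla u,
\end{equation}
since then $S\nabla u=F$.

\begin{definition}
A mode of degree $\ell\ge10$ is a smooth family of eigenpairs, $-\Delta_{h_\tau}\varphi_\tau=\lambda_\tau\varphi_\tau$, with $\lambda_0=\ell(\ell+m-1)$. An amplitude of the mode is a solution of
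\[
\ddot y+(m-1)a\dot y=\lambda_{\tau(t)}\,y
\]
which is a positive multiple of $e^{\ell t}$ for $t\le0$. Its exponent is $\alpha=\dot y/y$.
\end{definition}

On any interval where $\varphi_{\tau(t)}$ does not depend on $t$, we have $\cL(y\varphi)=0$. On the unit ball $y\varphi$ is a harmonic polynomial. Finally, we write $\widetilde M(t)$ for the maximum of $|u|$ on $\{|x|=R(t)\}$.

\subsection{Theorem for dimension four and above}

\begin{theorem}\label{four}
Let $n\ge4$ and $\eps>0$. There is $d=d(\eps)$ with the following property. For every positive function $\Psi$ with $\Psi(r)=o(\log r)$, there are a smooth metric $g$ on $\RR^n$ with
\begin{equation}\label{metric}
\Ric_g\ge0,\qquad(1+\eps)^{-1}g_{\rm Eucl}\le g\le(1+\eps)g_{\rm Eucl},
\end{equation}
and a harmonic function $u$ of polynomial growth of order at most $d$ such that, for every choice of the pole,
\[
\limsup_{r\to\infty}\frac{U(r)}{\Psi(r)}=\limsup_{r\to\infty}\frac1{\Psi(r)}\int_r^{er}\frac{U(s)}s\,ds=\infty .
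\]
If $n=4$, then $g$ also has quadratic curvature decay.
\end{theorem}

Note that \eqref{metric} implies completeness and Euclidean volume growth.

\begin{proof}
We may assume $\eps<1$. The first three lemmas hold for both $m=2$ and $m=3$.

\begin{lemma}\label{curv}
If $\gamma$ is small in terms of $\eps$ and $L_*$ is large, then every cone-like metric satisfies \eqref{metric} and has quadratic curvature decay.
\end{lemma}

\begin{proof}
The bi-Lipschitz bound follows from \eqref{link}, \eqref{radius} and $|S|\le\gamma$.

Let $B=\frac12h^{-1}\dot h$, which is trace free. The shape operator of the spheres in $\bar g$ is $f^{-1}(a\,\mathrm{Id}+B)$. By the Riccati, Codazzi and Gauss equations, the Ricci tensor of $\bar g$ has the following components in a $\hat g$-orthonormal frame:
\begin{align*}
\text{radial:}\quad&-m\dot a-|B|^2,\\
\text{mixed:}\quad&\dv_hB,\\
\text{tangential:}\quad&\Ric_h-\big((m-1)a^2+\dot a\big)\mathrm{Id}-\dot B-(m-1)aB .
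\end{align*}
For $t\le1$ the link is round and $a\le1$, so this tensor is nonnegative. For $t\ge1$ we have $a^2\le1-9\gamma$, and hence $\Ric_h-(m-1)a^2\,\mathrm{Id}\ge5\gamma$. In the first and fifth parts of a step, $B$ and $S$ vanish and $\dot a\le0$. So $\Ric_g\ge0$ there.

In the middle three parts write $L=L_k$. Then $-\dot a=L^{-3/2}$, while $B$, $\dot B$ and $\dv_hB$ are $O(1/L)$. The radial entry is at least $2L^{-3/2}-CL^{-2}$. The tangential block is at least $4\gamma$, and the mixed entries are $O(1/L)$. It follows that $\Ric_{\bar g}\ge L^{-3/2}\hat g$ when $L_*$ is large.

Near any sphere $\{t=t'\}$, the metric $\bar g/f(t')^2$ has uniformly bounded geometry, and constant rescaling does not change the Ricci tensor. Therefore $|\Ric_g-\Ric_{\bar g}|_{\hat g}\le C\|S\|_{C^2}\le CL^{-7/4}$, and so $\Ric_g\ge0$. The same rescaling gives $|\Rm_g|\le Cf^{-2}\le CR^{-2}$.
\end{proof}

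\begin{lemma}\label{exponent}
If $L_*$ is large, every amplitude is positive and its exponent satisfies
\[
\sqrt{\l\smash{\lambda}_{\tau(t)}}-2\le\alpha(t)\le\sqrt{\smash{\lambda}_{\tau(t)}}+1 .
\]
In particular $\ell/2\le\alpha\le2\ell$.
\end{lemma}

\begin{proof}
Put $\sigma(t)=\lambda_{\tau(t)}^{1/2}$. The first variation formula and \eqref{link} give $|\partial_\tau\log\lambda_\tau|\le2$. So $|\dot\sigma|\le|\dot\tau|\sigma\le\sigma$. The exponent solves
\begin{equation}\label{ric}
\dot\alpha+\alpha^2+(m-1)a\alpha-\sigma^2=0 .
\end{equation}
Substituting $\sigma+1$ for $\alpha$ makes the left side at least $\dot\sigma+2\sigma>0$. Substituting $\sigma-2$ makes it at most $\dot\sigma-2\sigma<0$. For $t\le0$ we have $\alpha=\ell\in[\sigma-1,\sigma]$. Hence $\alpha$ stays between the two barriers.
\end{proof}

The next lemma passes from exponents to the frequency. We regard a function on $(\RR^{m+1},g)$ also as a function on the product with $\RR^{n-m-1}$. The product metric again satisfies \eqref{metric}.

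\begin{lemma}\label{read}
Let $u$ be harmonic for a cone-like metric. Suppose that on the fifth part of the $k$-th step $u=y_k\varphi_k$, where $y_k$ is an amplitude of a mode $\varphi_k$ of degree $\ell_k$. Fix $n\ge m+1$ and a pole. Then for all large $k$ there is $r_k$ with
\[
[r_k,er_k]\subset[e^{t_k/3},e^{2t_k}],\qquad\int_{r_k}^{er_k}\frac{U(s)}s\,ds\ge\frac{\ell_k}4 .
\]
\end{lemma}

\begin{proof}
By \eqref{metric} and the maximum principle, $M(R(t)/2)\le\widetilde M(t)\le M(2R(t))$ for large $t$. Let $s_1=R(t_k-L_k)/4$ and $s_2=12R(t_k)$. From \eqref{local}, \eqref{compare} and Lemma \ref{exponent},
\[
\int_{s_1}^{s_2}\frac{U(s)}s\,ds\ge\log\frac{\widetilde M(t_k)}{\widetilde M(t_k-L_k)}-C\ge\frac{\ell_kL_k}2-C .
\]
By \eqref{radius}, at most $L_k+5$ intervals $[r,er]$ with $r\in[s_1,s_2]$ cover $[s_1,s_2]$. For large $k$ they all lie in $[e^{t_k/3},e^{2t_k}]$. Since $L_k\to\infty$, one of them has the required property.
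\end{proof}

From now on $m=3$. Regard $\Sp^3$ as the unit sphere in $\mathbb C^2$. Let $\xi$ generate the Hopf action $z\mapsto e^{i\theta}z$, and let $\xi^\flat$ be its round dual. The Berger metrics
\[
h_\tau=e^{-\tau}h_0+(e^{2\tau}-e^{-\tau})\,\xi^\flat\otimes\xi^\flat
\]
have the round volume form. Their Ricci eigenvalues are $2e^{4\tau}$ and $4e^\tau-2e^{4\tau}$, and both are at least $2-8\gamma$. So they form a link family. Their Laplacians are $e^\tau(\Delta_{h_0}-\xi^2)+e^{-2\tau}\xi^2$.

For even $\ell=2j$, with $P_j$ the Legendre polynomial, let
\[
X_\ell=\operatorname{Re}(z_1^\ell+z_2^\ell),\qquad Y_\ell=P_j(|z_1|^2-|z_2|^2).
\]
These are spherical harmonics of degree $\ell$, with $\xi^2X_\ell=-\ell^2X_\ell$ and $\xi Y_\ell=0$. They are therefore modes which do not depend on $\tau$. Their eigenvalues are $\ell^2e^{-2\tau}+2\ell e^\tau$ and $\ell(\ell+2)e^\tau$. By Lemma \ref{exponent} their exponents satisfy
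\begin{equation}\label{rates}
|\alpha-\ell e^{-\tau}|\le3\quad\text{for }X_\ell,\qquad|\alpha-\ell e^{\tau/2}|\le3\quad\text{for }Y_\ell .
\end{equation}

If $Z$ is either of these functions, then in the round metric
\begin{equation}\label{nondeg}
\max|Z|=1,\qquad\|Z\|_{C^i}\le C_i\ell^i,\qquad Z^2+\ell^{-2}|\nabla Z|^2\ge2^{-\ell}.
\end{equation}
The second statement follows from the first by interior estimates for the harmonic polynomial. For $X_\ell$ the first is clear, and the last expression equals $|z_1|^{2\ell-2}+|z_2|^{2\ell-2}\ge2^{1-\ell}$. For $Y_\ell$ we use Sonin's function
\[
Y_\ell^2+\frac{|\nabla Y_\ell|^2}{\ell(\ell+2)}=P_j(x)^2+\frac{(1-x^2)P_j'(x)^2}{j(j+1)},\qquad x=|z_1|^2-|z_2|^2 .
\]
By Legendre's equation its derivative in $x$ is $2xP_j'(x)^2/(j(j+1))$. So it lies between its value at $x=0$ and its value $1$ at $x=\pm1$. The value at $0$ is at least $4^{-j}$, because $|P_j(0)|=2^{-j}\binom j{j/2}$ for even $j$, and $P_j'(0)=jP_{j-1}(0)$ for odd $j$. This proves \eqref{nondeg}.

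We can now prescribe the degree of a harmonic function step by step. It is essential that $L_*$ does not depend on the degrees.

\begin{lemma}\label{degrees}
Let $L_*$ be large and let \eqref{lengths} hold. Let $\ell_0,\ell_1,\dots$ be even integers with
\begin{equation}\label{admissible}
\ell_k\ge24/\gamma,\qquad\ell_{k-1}\le e^\gamma\ell_k .
\end{equation}
Then there are a cone-like metric on $\RR^4$ and a harmonic function $u$ satisfying the hypothesis of Lemma \ref{read}, such that
\begin{equation}\label{growth}
\log\widetilde M(t)\le C+4\int_1^t\ell(t')\,dt'\qquad(t\ge1).
\end{equation}
Here $\ell(t)=\ell_k$ on the $k$-th step.
\end{lemma}

\begin{proof}
Let $Z_k=X_{\ell_k}$ for odd $k$, and $Z_k=Y_{\ell_k}$ for even $k$. For $k\ge1$ let $\tau_k=(-1)^k\gamma$. Choose amplitudes $y_k$ of the $Z_k$, normalized successively by $y_k(c_k)=y_{k-1}(c_k)$, and let $\alpha_k$ be their exponents. Where $\tau=\tau_k$, \eqref{rates} and \eqref{admissible} give
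\begin{equation}\label{gap}
\alpha_k-\alpha_{k-1}\ge\ell_k\min\{e^\gamma-e^{\gamma/2},\,e^{\gamma/2}-1\}-6\ge\gamma\ell_k/4 .
\end{equation}
Put $u=y_0Z_0$ for $t\le1$. On the $k$-th step, with $L=L_k$, put
\begin{equation}\label{glue}
u=\chi(c_k+L-t)\,y_{k-1}Z_{k-1}+\chi(t-c_k+L)\,y_kZ_k .
\end{equation}
This function is smooth on $\RR^4$. It equals $y_{k-1}Z_{k-1}$ in the first two parts of the step and $y_kZ_k$ in the fifth. Moreover $\cL u=0$ except in the interior of the two slabs $c_k-L\le t\le c_k-L+1$ and $c_k+L-1\le t\le c_k+L$.

On either slab we have $u=yZ+\tilde\chi\,\tilde y\tilde Z$. Here $yZ$ is the term whose cutoff equals $1$, and $\tilde\chi$ is the other cutoff. By \eqref{gap},
\[
\tilde y/y\le\delta:=e^{-\gamma\ell_k(L-1)/4}.
\]
Also $\cL u=E(t)\tilde Z$, where $E=\ddot{\tilde\chi}\tilde y+2\dot{\tilde\chi}(\dot{\tilde y}+a\tilde y)$. Let $\tilde\lambda$ be the eigenvalue of $\tilde Z$. Then $F=\tilde\lambda^{-1}E\,\nabla_h\tilde Z$ satisfies $\dv_hF=-\cL u$, and it vanishes near the ends of the slab.

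Both degrees are at most $2\ell_k$. By \eqref{nondeg}, Lemma \ref{exponent} and the equation for the amplitudes, the following bounds hold at each point of the slab:
\begin{itemize}
\item the derivatives of $yZ$ of order at most three are bounded by $C\ell_k^3y$;
\item those of $\tilde\chi\tilde y\tilde Z$ of order at most three, and those of $F$ of order at most two, are bounded by $C\ell_k^4\delta y$;
\item $|\nabla(yZ)|\ge c\,2^{-\ell_k}y$.
\end{itemize}
If $L_*$ is large, it follows that $|\nabla u|\ge\frac c2\,2^{-\ell_k}y$. Define $S$ by \eqref{S} on the slabs, and by $0$ elsewhere. The factor $y$ cancels in \eqref{S}. So there is a constant $C_1$, independent of $k$ and of the degrees, such that
\[
\|S\|_{C^2}\le e^{C_1\ell_k}\delta\le e^{-\gamma L/8}\le L^{-7/4},
\]
provided $L_*$ is large. Thus $S$ defines a cone-like metric, and $u$ is harmonic for it by \eqref{harm}.

Let $A(t)=y_0(t)$ for $t\le c_1$, and $A(t)=y_k(t)$ on $[c_k,c_{k+1}]$. This function is continuous, and $\dot A/A\le4\ell(t)$. By \eqref{gap} and \eqref{glue}, $\widetilde M\le2A$. This gives \eqref{growth}.
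\end{proof}

It remains to choose the degrees and the lengths. Let $\kappa=e^{\gamma/4}$ and
\[
N_j=2\big\lceil24\gamma^{-1}\kappa^{2j}\big\rceil,\qquad j\ge0 .
\]
Then $N_{j+1}\le e^\gamma N_j$ and $4\kappa^{2j}\le N_j\le C\kappa^{2j}$. Put $\ell_0=N_0$, and group the steps into consecutive blocks. The $i$-th block depends on $\Lambda_i=4^i\Lambda$ and on an integer $J=J_i$. With $W_i=\Lambda_i\kappa^{2J}$, its steps have the following pairs $(\ell_k,L_k)$:
\[
(N_0,W_i),\quad(N_J,\Lambda_i),\quad(N_{J-1},\Lambda_i\kappa),\quad\dots,\quad(N_0,\Lambda_i\kappa^J).
\]
Condition \eqref{admissible} holds. The block contributes at most $C\Lambda_i^{-1/2}$ to $\sum L_k^{-1/2}$, whatever $J$ is. So \eqref{lengths} holds when $\Lambda$ is large. We choose $J_i$ inductively, so large that the block begins before time $W_i$ and
\begin{equation}\label{choice}
\Psi(s)\le\frac{\log s}{i\Lambda_i}\qquad\text{for all }s\ge e^{W_i}.
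\end{equation}

Apply Lemma \ref{degrees}. The steps of the $i$-th block after the first contribute to $\int\ell$ the amount
\[
5\sum_{j=0}^JN_{J-j}\Lambda_i\kappa^j\le CW_i .
\]
They are preceded by a step of degree $N_0$ and duration $5W_i$. Hence $\int_1^t\ell\le Ct$, with $C$ depending only on $\gamma$. By \eqref{growth} and \eqref{radius}, $u$ has polynomial growth of an order $d$ that depends only on $\eps$.

Finally, let the $k$-th step be the second step of the $i$-th block. Then $5W_i\le t_k\le11W_i$. For large $i$, Lemma \ref{read} gives an interval $[r_k,er_k]\subset[e^{W_i},e^{22W_i}]$ on which the logarithmic average of $U$ is at least $N_J/4\ge\kappa^{2J}$. On this interval $\Psi\le22\kappa^{2J}/i$, by \eqref{choice}. So both upper limits in the theorem are infinite. The assertions about the metric follow from Lemma \ref{curv}, after taking the product with $\RR^{n-4}$.
\end{proof}

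\noindent\textbf{Remark.} By Theorem \ref{upper}, when $n=4$ the condition $\Psi=o(\log r)$ cannot be weakened. Without curvature decay there is still little room. Indeed, \eqref{local} and \eqref{compare} show that $\int_r^{er}U(s)\,ds/s\le d\log r+C$ for every harmonic function of order at most $d$. The examples have tangent cones at infinity over each of $h_\gamma$ and $h_{-\gamma}$, suitably scaled, so they do not conflict with \cite{Xu}.

\section{Cone-like Metrics in Dimension Three}

\subsection{Notation and definitions}

Now $m=2$. Two new difficulties arise. The eigenfunctions move with the link, and one of the two families of modes vanishes to high order at the poles, where \eqref{S} cannot be used.

On $\Sp^2$ let $x\in[-1,1]$ be the height and $\theta$ the longitude, and let $w=(1-x^2)^{1/2}e^{i\theta}$. The function $w$ and the vector fields $\partial_\theta$ and $(1-x^2)\partial_x$ are smooth on $\Sp^2$. Put
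\[
p=(1-x^2)\big(1+\tau(1-x^2)\big),\qquad h_\tau=p^{-1}dx^2+p\,d\theta^2 .
\]
These metrics are smooth. Their area form is $dx\,d\theta$, and their Gauss curvature is $-p''/2=1+\tau(2-6x^2)\ge1-4\gamma$. So they form a link family, with $\Delta_h=\partial_xp\,\partial_x+p^{-1}\partial_\theta^2$.

For $q\ge0$ let $\mathcal V_q$ be the space of functions $\zeta(x)\operatorname{Re}w^q$ with $\zeta\in C^\infty[-1,1]$. It is preserved by $\Delta_h$. The eigenvalue problem in $\mathcal V_q$ is a Sturm--Liouville problem with regular singular endpoints. Its eigenvalues are simple, so the eigenpairs are smooth in $\tau$. For each eigenfunction, $\zeta(\pm1)\ne0$ and the zeros of $\zeta$ are simple. For the first one, $\zeta>0$. We normalize all eigenfunctions in $L^2$.

\begin{definition}
The zonal mode $\mathcal P_j$ is the mode of degree $j$ in $\mathcal V_0$. The sectoral mode $\mathcal Q_q$ is the first mode in $\mathcal V_q$. It has degree $q$.
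\end{definition}

Note that $\mathcal P_j$ and $\nabla_h\mathcal P_j$ have no common zero. At $\tau=-\gamma$ we have $p\le1-x^2$ and $p\le1-\gamma$. By the min-max principle,
\begin{equation}\label{cross}
\lambda(\mathcal P_j)\le j(j+1),\qquad\lambda(\mathcal Q_q)\ge q^2/(1-\gamma)\qquad\text{at }\tau=-\gamma .
\end{equation}

\subsection{Theorem for dimension three}

\begin{theorem}\label{three}
For every $\eps>0$ there are a smooth metric on $\RR^3$, satisfying \eqref{metric} and having quadratic curvature decay, and a harmonic function of polynomial growth whose frequency is unbounded for every choice of the pole.
\end{theorem}

\begin{proof}
Let $j_*=\lceil6+22/\gamma\rceil$. Let $j_0,j_1,\dots$ be the sequence obtained by writing the strings
\[
j_*,\ j_*,\ j_*+\nu,\ j_*+\nu-1,\ \dots,\ j_*+1\qquad(\nu=1,2,\dots)
\]
one after another. Thus $j_{i+1}\ge j_i-1$. Define
\[
\varphi_{2i}=\mathcal P_{j_i},\quad\tau_{2i}=0,\qquad
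\varphi_{2i+1}=\mathcal Q_{j_i-6},\quad\tau_{2i+1}=-\gamma .
\]
Take amplitudes $y_k$ of the $\varphi_k$ with $y_k(c_k)=y_{k-1}(c_k)$, and define $A(t)$ as in the proof of Lemma \ref{degrees}.

At $\tau=\tau_k$ we have $\sqrt{\lambda(\varphi_k)}-\sqrt{\lambda(\varphi_{k-1})}\ge4$. For odd $k$ this follows from \eqref{cross}, since $(j-6)(1+\gamma/2)\ge j+5$ when $j\ge j_*$. For even $k$ it follows from $j_{i+1}\ge j_i-1$. By Lemma \ref{exponent},
\begin{equation}\label{gap3}
\alpha_k-\alpha_{k-1}\ge1\qquad\text{where }\tau=\tau_k .
\end{equation}

\begin{lemma}\label{step3}
There are constants $L_k^*$ and $C_k$, depending only on $\gamma$, $\varphi_{k-1}$ and $\varphi_k$, with the following property. If $L_k\ge L_k^*$, then on the $k$-th step there are a field $S$ as in Definition \ref{conelike} and a smooth solution $u$ of \eqref{harm}, with $S\nabla u$ tangent to the spheres. The function $u$ equals $y_{k-1}\varphi_{k-1}$ on the first part and $y_k\varphi_k$ on the fifth. On the whole step $\widetilde M\le C_kA$.
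\end{lemma}

\begin{proof}
Write $L=L_k$. Constants in this proof depend only on $\gamma$ and the two modes. They do not depend on the earlier steps, because by Lemma \ref{exponent} and \eqref{ric} all derivatives of the exponents are bounded by such constants. It suffices to construct $S$ with $\|S\|_{C^2}=O(L^{-2})$.

\medskip\noindent\textbf{Step I: moving the link.}
Consider the second part, and drop the index from $\varphi_{k-1}$, $y_{k-1}$ and $\alpha_{k-1}$. We use the usual first order adiabatic correction. Differentiating \eqref{ric} gives
\[
\ddot\alpha+(2\alpha+a)\dot\alpha=\dot\lambda-\dot a\alpha=O(1/L)
\]
throughout the step. Since $2\alpha+a\ge1$, after time $L$ we have $\dot\alpha=O(1/L)$. Differentiating further gives the same bound for the higher derivatives of $\alpha$ on the second part.

The normalization makes $\partial_\tau\varphi$ orthogonal to $\varphi$, and $\lambda$ is simple in the space $\mathcal V_q$ containing $\varphi$. So there is a smooth family $\psi_\tau\in\mathcal V_q$ with $(\Delta_h+\lambda)\psi=-\partial_\tau\varphi$. Both $\varphi$ and $\psi$ have mean zero. Put
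\[
u=y\,(\varphi+\eta),\qquad\eta=(2\alpha+a)\,\dot\tau\,\psi .
\]
For any function $v$ we have $\cL(yv)=y\big((\Delta_h+\lambda)v+(2\alpha+a)\dot v+\ddot v\big)$. The terms of order $1/L$ therefore cancel, and
\[
\cL u=y\big(\ddot\varphi+(2\alpha+a)\dot\eta+\ddot\eta\big).
\]
The bracket vanishes near the ends of the second part. It is a finite combination of fixed smooth families in $\mathcal V_q$, with coefficients that are $O(L^{-2})$ together with their derivatives.

If $\varphi$ is zonal, then $|\nabla u|\ge cy$ for large $L$. Since $\cL u$ has mean zero on each sphere, we can take $F=-\nabla_h\Delta_h^{-1}\cL u$ in \eqref{S}.

If $\varphi=\mathcal Q_q$, then $u=y\,\zeta\operatorname{Re}w^q$, where $\zeta=\zeta(t,x)$ is bounded below for large $L$. So $\cL u/u$ is a smooth function of $(t,x)$, of size $O(L^{-2})$ in $C^2$. We take $S=q^{-2}(\cL u/u)\,\partial_\theta\otimes\partial_\theta$. Since $u_{\theta\theta}=-q^2u$, equation \eqref{harm} holds.

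\medskip\noindent\textbf{Step II: changing the mode.}
On the third and fourth parts define $u$ by \eqref{glue}, with $\varphi_{k-1},\varphi_k$ in place of $Z_{k-1},Z_k$. As before, $\cL u$ is supported in two slabs of width one. On each, $u$ is the sum of a large term with amplitude $y$ and a small term $v$. By \eqref{gap3}, $v$ and each of its derivatives are $O(\delta y)$, where $\delta=e^{-L}$. If the large term is zonal, then $|\nabla u|\ge cy$, and \eqref{S} gives $\|S\|_{C^2}=O(\delta)$ as in Lemma \ref{degrees}.

Suppose now that the large term is sectoral. Write it as $z\cos q\theta$, where $z=y\,(1-x^2)^{q/2}\zeta(x)$ and $\zeta>0$. Then $v=v(t,x)$ is zonal. We first modify $v$ inside the slab. Near $x=1$ we have $p=2(1-x)+O((1-x)^2)$, and so
\[
\cL\big(c(t)(1-x)^{i+1}\big)=2(i+1)^2c(t)(1-x)^i+O\big((1-x)^{i+1}\big).
\]
We subtract terms of this form for $i=0,\dots,q-1$, cut off away from $x=1$, so as to remove the first $q$ Taylor coefficients of $\cL v$ at $x=1$. We do the same at $x=-1$. Then we restore $\int v\,dx=0$ by subtracting $c(t)$ times a fixed bump function supported near $x=0$. All these coefficients vanish near the ends of the slab, and are $O(\delta y)$ with their derivatives.

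For the new $v$, put $u=z\cos q\theta+v$. Then $E=\cL u=\cL v$ is divisible by $(1-x^2)^q$ and has mean zero on each sphere. Hence $\Phi=\int_{-1}^xE\,dx$ is divisible by $(1-x^2)^{q+1}$. Define
\[
\mu=\frac{2\Phi}{qz},\qquad s_0=\frac{\mu v_x}{qz},\qquad s_1=\frac{\mu z_x+E/q}{qz},
\]
\[
S=\mu\sin q\theta\,(\partial_x\otimes\partial_\theta+\partial_\theta\otimes\partial_x)+(s_0+s_1\cos q\theta)\,\partial_\theta\otimes\partial_\theta .
\]
Substituting $u_\theta=-qz\sin q\theta$ and $u_x=z_x\cos q\theta+v_x$, we find
\[
S\nabla u=-\Phi\,(1-\cos2q\theta)\,\partial_x-\frac E{2q}\sin2q\theta\,\partial_\theta .
\]
The divergence of this field with respect to $dx\,d\theta$ is $-E$. So \eqref{harm} holds.

To see that $S$ is smooth at the poles, observe that
\[
\frac{e^{iq\theta}}z=\frac{w^q}{y\,\zeta\,(1-x^2)^q},\qquad
z^2=y^2\zeta^2(1-x^2)^q,\qquad
\frac{z_x}z=\frac{\zeta'}\zeta-\frac{qx}{1-x^2}.
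\]
By the divisibility of $E$ and $\Phi$, the functions $s_0$, $s_1\cos q\theta$ and $\mu\sin q\theta/(1-x^2)$ are smooth on the slab, and they are $O(\delta)$ in $C^2$. As $(1-x^2)\partial_x$ is a smooth field, $S$ is smooth and $\|S\|_{C^2}=O(\delta)$.

In both steps $|u|\le C_kA$ by construction.
\end{proof}

We now choose the lengths. We require \eqref{lengths}, together with $L_k\ge L_k^*$ and $L_k\ge\log C_{k+1}$. These conditions persist when any $L_k$ is increased. In each string, call the step that leaves the first zonal mode $\mathcal P_{j_*}$ a \emph{resting} step. It involves only degrees at most $j_*$. Let $\bar\ell_k$ be the larger of the two degrees in the $k$-th step. First fix the lengths of all the other steps. Then make the length of each resting step at least $\sum\bar\ell_kL_k$, the sum being over the steps between it and the next resting step.

Put $u=y_0\varphi_0$ for $t\le1$, and continue it by Lemma \ref{step3}. We obtain a cone-like metric on $\RR^3$ and a harmonic function $u$. The metric has the required properties by Lemma \ref{curv}. On the $k$-th step $\dot A/A\le2\bar\ell_k$, so our choice of lengths gives $\log A(t)\le C+2(j_*+1)t$. From the second step on, $\widetilde M(t)\le C_kA(t)\le e^tA(t)$. Hence $u$ has polynomial growth, by \eqref{radius}. The degrees of the $\varphi_k$ are unbounded, so Lemma \ref{read} shows that the frequency is unbounded.
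\end{proof}

\begin{thebibliography}{99}

\bibitem{CC} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem{CM1} T. H. Colding, W. P. Minicozzi II, \emph{Harmonic functions with polynomial growth}, J. Differential Geom. 46 (1997), 1--77.

\bibitem{CM2} T. H. Colding, W. P. Minicozzi II, \emph{Large scale behavior of kernels of Schr\"odinger operators}, Amer. J. Math. 119 (1997), 1355--1398.

\bibitem{CN} T. H. Colding, A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013), 134--148.

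\bibitem{Fil} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001), 3078--3086.

\bibitem{GL} N. Garofalo, F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986), 245--268.

\bibitem{JK} J. Jost, H. Karcher, \emph{Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. 40 (1982), 27--77.

\bibitem{KLP} S. Krymskii, A. Logunov, F. Pagano, \emph{Eigenfunctions with double exponential rate of localization}, preprint, 2025.

\bibitem{LS} P. Li, R. Schoen, \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. 153 (1984), 279--301.

\bibitem{Mil} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.

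\bibitem{OA1} OpenAI, \emph{A counterexample to integer-degree harmonic dimension comparison}, preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{A three-dimensional counterexample to integer-degree harmonic dimension comparison}, preprint, September 2026, github.com/openai/math.

\bibitem{Per} G. Perelman, \emph{A complete Riemannian manifold of positive Ricci curvature with Euclidean volume growth and nonunique asymptotic cone}, Comparison Geometry, MSRI Publ. 30 (1997), 165--166.

\bibitem{Plis} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

\bibitem{Ram} K. Ramachandran, \emph{Asymptotic behavior of positive harmonic functions in certain unbounded domains}, arXiv preprint, November 2012.

\bibitem{Xu} G. Xu, \emph{Three circles theorems for harmonic functions}, Math. Ann. 366 (2016), 1281--1317; arXiv:1601.02066.

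\bibitem{Yau} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975), 201--228.

\end{thebibliography}

\end{document}
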